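\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[nameinlink,noabbrev,capitalise]{cleveref}

\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\crefname{lemma}{Lemma}{Lemmas}
\Crefname{lemma}{Lemma}{Lemmas}

\newcommand{\val}{\operatorname{val}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title{A Subexponential Algorithm for the Turnpike Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

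\begin{abstract}
Let $A$ be a set of $n$ points on the real line. The turnpike problem, also
known as the partial digest problem, asks to recover $A$ from the multiset of
its pairwise distances. We give a deterministic algorithm that lists all
solutions in $2^{O(\sqrt n\log^5 n)}$ time, whatever the size of the
coordinates. To our knowledge this is the first subexponential bound valid for
all inputs. The backtracking algorithm of Skiena, Smith, and
Lemke~\cite{SSL90} takes $O(2^nn\log n)$ time, and the factoring algorithm of
Lemke and Werman~\cite{LW88} is polynomial in the largest distance, which can
be exponential in $n$. One step of our algorithm resembles the carry-free lift and linear hash
that Vaughn~\cite{Vau26} uses for sparse convolution. We take digits with
respect to $\widetilde O(\sqrt n)$ generators drawn from the input, and show
that the points these generators miss can be read off from the distances.
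Whether the problem can be solved in polynomial time remains open.
\end{abstract}

\section{Introduction}
The distance multiset of a set $A\subset\R$ of $n$ points consists of the
$\binom n2$ numbers $a-a'$ with $a,a'\in A$ and $a>a'$. In the turnpike problem
we are given this multiset, without labels, and must reconstruct $A$. Questions
of this kind go back to X-ray crystallography~\cite{Pat44}, and the problem
reappears in DNA restriction mapping and as phase retrieval for sparse binary
signals. It is known neither to be in P nor to be NP-hard. Rosenblatt and
Seymour~\cite{RS82} connected it to polynomial factoring, and Lemke and
Werman~\cite{LW88} used this connection to solve integer instances in time
polynomial in the largest distance. For arbitrary coordinates, Skiena, Smith,
and Lemke~\cite{SSL90} gave a backtracking algorithm that runs in
$O(2^nn\log n)$ time, and Zhang~\cite{Zha94} found inputs on which it does take
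exponential time. Later work solved special or random classes of instances in
polynomial time~\cite{Dak00,JOH17} and proved NP-hardness when distances may be
missing or spurious~\cite{CEP05}. We know of no earlier algorithm that takes
$2^{o(n)}$ time on every input. Compressing the coordinates before factoring is
not enough: if $A$ contains $0,1,2,4,\dots,2^{\lfloor n/2\rfloor}$, then every
integer set with the same pattern of equal differences has diameter at least
$2^{\lfloor n/2\rfloor}$.

We show that exponential time is not needed.

\begin{restatable}[Turnpike reconstruction]{theorem}{mainthm}
\label{thm:main}
There is a deterministic algorithm that, given a multiset $D$ of $\binom n2$
positive reals, lists every $n$-point set $A\subset\R$ with $\min A=0$ and
distance multiset $D$ in time
\[
    2^{O(\sqrt n\log^5 n)}.
\]
\end{restatable}

The input numbers are only added, subtracted, and compared. The proof uses
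nothing about $\R$ beyond its being a totally ordered abelian group. Ordering
$\R^k$ lexicographically, it therefore also recovers a point set in any
dimension from its difference vectors, which is the chords'
problem~\cite{DGN02}. The theorem falls short of polynomial time, and it does
not rule out NP-hardness.

\paragraph{Technical overview.}
Put $P(x)=\sum_{a\in A}x^a$. The input is the product $Q=P(x)P(1/x)$, so we
have to undo a sparse nonnegative convolution. If the points are integers of
size at most $N$, factoring $Q$ does this in $N^{O(1)}$ time. Factoring is our
dense algorithm.

Vaughn~\cite{Vau26} reduces sparse convolution to dense convolution by writing
each index as a vector of $d$ digits, adding these vectors without carrying,
and hashing them with an inner product, which is exactly additive. There the
inputs are lifted, and each output coefficient splits among at most $2^d$ carry
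patterns. We are given only the output and cannot tell how its coefficients
split, so we need a lift that splits nothing. We obtain one from
\emph{generators} chosen among the given distances.
Suppose every point is a combination of $d$ generators with small integer
coefficients. Then the inner product with a vector orthogonal to all additive
coincidences gives an equivalent instance with $N=2^{\widetilde O(d)}$. Hence we
can afford $d=\widetilde O(\sqrt n)$, and we can also afford to guess the
generators.

A set in general position has no such generators, but it is easy for a
different reason. After guessing a point $j\in A$, we can decide whether a
candidate $c$ belongs to $A$ by reading the multiplicity of the difference
$c-j$. This test is spoiled by a \emph{collision} $c-j=\pm(v-u)$ with other
points $u,v\in A$. The main observation is that collisions help the lift. If
$j$ and $u$ are generators, then $c+v$ or $c-v$ is a short combination of
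generators, so a single further generator would cover both $c$ and $v$. We
record this by placing $c$ and $v$ in one \emph{class}. If $c$ collides for a
constant fraction of the points $j$, a birthday argument finds a suitable pair
$(j,u)$ among $\widetilde O(\sqrt n)$ random points. In each round, then, a
class is either read off or merged with another class. As in the recovery
passes of~\cite{BFN22,Vau26}, what has been read off is subtracted from later
measurements.

Two things can go wrong. The birthday argument needs the points $u$ to be
spread out. When they are not, a few generators merge many classes at once, so
we add such generators in advance. Also, a nearly symmetric set hides from our
test the difference between a point and its mirror image. In that case most
classes share the symmetry, and these classes are determined anyway because $P$
has only coefficients $0$ and $1$.

After $O(\log n)$ rounds, every point that is still unknown is a short
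combination of generators. If the known points are too, we lift and factor.
Otherwise some class of known points is isolated from the rest. Its cross term
with $P$ is then visible in $Q$, and $P$ follows from the quadratic formula.

Several ingredients have precedents. Determinant bounds for integer models of
additive structure are standard; see Konyagin and Lev~\cite{KL00}. Fischer,
Polak, and Schmidt~\cite{FPS26} cover reals by few generators in order to pass
to integers for 3SUM. Testing candidates against a few known points is used
in~\cite{SSL90,JOH17}. The sampling argument resembles that of Katz and
Trevisan~\cite{KT00} for locally decodable codes, and the classes are counted
as in Bor\r{u}vka's algorithm.

\section{Preliminaries}
We assume $n\ge2$. A step of computation is a bit operation, or an addition,
subtraction, or comparison of numbers derived from the input. For $\ell$-bit
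integer inputs, each step costs $(n\ell)^{O(1)}$ bit operations.

Let $C$ be the set consisting of $0$ and the values occurring in $D$, and let
$M=|C|\le n^2$. We call the elements of $C$ \emph{candidates}. Throughout the
analysis, $A$ is one fixed solution with $\min A=0$, so that
$0\in A\subseteq C$. For $S\subseteq C$ we write $A_S=A\cap S$. It suffices to
compute a list of sets that contains $A$, because each entry can be checked
against $D$ in polynomial time.

A \emph{polynomial} is a finite sum $F=\sum_eF_ex^e$ with integer coefficients
and real exponents. Comparing top terms shows that polynomials form an integral
domain. We write $\overline F=\sum_eF_ex^{-e}$ and
$F|_W=\sum_{e\in W}F_ex^e$. The \emph{phase} of a nonzero $F$ is the element
$F/\overline F$ of the field of fractions. For finite $S,R\subset\R$, define
\[
    P_S=\sum_{a\in S}x^a,\qquad
    Q_S=P_S\overline{P_S},\qquad
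    X(S,R)=P_S\overline{P_R}+P_R\overline{P_S}.
\]
We call $X(S,R)$ a \emph{cross term}, and the phase of a nonempty set $S$ is
that of $P_S$. The input determines
\[
    Q:=Q_A=n+\sum_{e\in D}(x^e+x^{-e}).
\]

We use three classical results. First, a polynomial in $\Z[x]$ can be factored
into irreducibles in deterministic time polynomial in its degree and
coefficient length~\cite{LLL82}. The other two concern the Mahler measure
$\mu(f)=\prod_{f(z)=0}\max\{1,|z|\}$ of a monic $f\in\Z[x]$, which is
multiplicative. Landau's inequality says that $\mu(f)$ is at most the Euclidean
norm of the coefficient vector. For $f(0)\ne0$, let $f^\dagger$ be the monic
polynomial whose roots are the inverses of those of $f$. Smyth's
theorem~\cite{Smy71} says that $\mu(f)>1.32$ if $f$ is irreducible and
$f\ne f^\dagger$. We include the short derivation of the dense algorithm from
these facts.

\begin{lemma}[Dense reconstruction~\cite{LW88}]
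\label{lem:dense}
Let $S\subset\Z$ have $n$ elements and diameter $N$. Given $Q_S$, one can
compute in $N^{O(1)}$ time a list that contains $S-\min S$.
\end{lemma}

\begin{proof}
Let $f=P_{S-\min S}$. It is monic with constant term $1$, and
$x^NQ_S=ff^\dagger$. Factor this product into monic irreducibles. A factor
$p$ with $p=p^\dagger$ has the same multiplicity in $f$ and in $f^\dagger$, so
its multiplicity in $f$ is known. Since $\mu(ff^\dagger)=\mu(f)^2\le n$, there
are at most $\log_{1.32}n\le2.5\log_2n$ other factors, counted with
multiplicity. We try all of the at most $n^{2.5}$ ways to choose those that
make up the rest of $f$.
\end{proof}

\section{Carry-Free Lift}
\label{sec:lift}

This section solves the instances whose points have short digit vectors with
respect to a few generators. For $G\subseteq C$ and an integer $\kappa\ge1$,
define
\[
    \val(\mathbf w)=\sum_{\gamma\in G}w_\gamma\gamma,
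    \qquad
    \Lambda(G,\kappa)=\{\val(\mathbf w):\mathbf w\in\Z^G,\
    \norm{\mathbf w}_1\le\kappa\}.
\]
This set is symmetric, contains $0$, and satisfies
$\Lambda(G,\kappa)+\Lambda(G,\kappa')\subseteq\Lambda(G,\kappa+\kappa')$. It
has at most $(2\kappa+1)^{|G|}$ elements, and we test membership in it by
enumeration.

\begin{lemma}[Carry-free hash]
\label{lem:hash}
Let $\emptyset\ne G\subseteq C$ and $B=C\cap\Lambda(G,\kappa)$. In
$(\kappa n)^{O(|G|)}$ time one can compute a map $h\colon B\to\Z$ with values
of magnitude $(\kappa n)^{O(|G|)}$ such that, for all $c_1,c_2,c_3,c_4\in B$,
\[
    c_1-c_2=c_3-c_4
    \quad\Longleftrightarrow\quad
    h(c_1)-h(c_2)=h(c_3)-h(c_4).
\]
\end{lemma}

\begin{proof}
Put $d=|G|$. For each $c\in B$, fix a digit vector $\widehat c\in\Z^G$ with
$\norm{\widehat c}_1\le\kappa$ and $\val(\widehat c)=c$. Consider the at most
$M^4$ vectors
$\mathbf w=\widehat c_1-\widehat c_2-\widehat c_3+\widehat c_4$. Call
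$\mathbf w$ a relation if $\val(\mathbf w)=0$, and let $L$ be the rational span
of the relations. The map $\val$ vanishes on every integer vector in $L$, so
none of the other vectors $\mathbf w$ lies in $L$.

Choose a basis of $L$ consisting of relations. By Cramer's rule, $L^\perp$ has
a basis $\mathbf z_0,\dots,\mathbf z_{e-1}$, with $e\le d$, whose entries are
$0$ or, up to sign, minors of the chosen basis. Relations have $\ell_1$ norm at
most $4\kappa$, so these entries are at most $(4\kappa)^d$ in magnitude.

If $\mathbf w$ is not a relation, then
$\sum_i\langle\mathbf w,\mathbf z_i\rangle\xi^i$ is a nonzero polynomial in
$\xi$ of degree less than $d$. Hence some $\xi\in\{1,\dots,dM^4\}$ is a root of
none of these polynomials, and we find it by trying them all. Let
$\boldsymbol\alpha=\sum_i\xi^i\mathbf z_i$ and
$h(c)=\langle\boldsymbol\alpha,\widehat c\rangle$. Then
$\langle\boldsymbol\alpha,\mathbf w\rangle=0$ exactly when $\mathbf w$ is a
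relation, which is the stated equivalence. Finally,
$|h(c)|\le\kappa d(dM^4)^d(4\kappa)^d=(\kappa n)^{O(d)}$, because
$d\le M\le n^2$.
\end{proof}

\begin{lemma}[Lifted reconstruction]
\label{lem:lifted}
Given $G$ and $\kappa$ with $A\subseteq\Lambda(G,\kappa)$, one can compute a
list containing $A$ in $(\kappa n)^{O(|G|)}$ time.
\end{lemma}

\begin{proof}
The set $G$ is nonempty because $n\ge2$. Take $B\supseteq A$ and $h$ from
\cref{lem:hash}. The case $c_3=c_4$ shows that $h$ is injective. Every exponent
of $Q$ can be written as $c-c'$ with $c,c'\in B$. Replace it by $h(c)-h(c')$,
which does not depend on the choice of $c$ and $c'$. The result is $Q_{h(A)}$.
Apply \cref{lem:dense} to it. For each listed set, output the preimages of its
at most $M$ translates that lie in $h(B)$.
\end{proof}

\section{Recovering Isolated Classes}
\label{sec:classes}

We now group together candidates that a single further generator would cover.
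Given $(G,\kappa)$, \emph{link} two candidates $c$ and $c'$ if $c+c'$ or $c-c'$
belongs to $\Lambda(G,\kappa)$. The \emph{classes} of $(G,\kappa)$ are the
connected components of the resulting graph on $C$. The class of $0$ is the
\emph{root class}, and the others are \emph{proper}. Enlarging $G$ or $\kappa$
can only merge classes.

\begin{lemma}[Classes]
\label{lem:classes}
The classes of $(G,\kappa)$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item The class of a candidate $r$ is contained in
      $\Lambda(G\cup\{r\},M\kappa)$. The root class is contained in
      $\Lambda(G,M\kappa)$.
\item Let $\mathcal F$ be a family of proper classes, and enlarge $G$ and
      $\kappa$. Suppose that $m$ members of $\mathcal F$ each end up in the
      root class or in the same class as another member. Then at most
      $|\mathcal F|-m/2$ of the new proper classes contain a member of
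      $\mathcal F$.
\end{enumerate}
\end{lemma}

\begin{proof}
A path of at most $M-1$ links from $r$ to $c$ shows that
$c\in\pm r+\Lambda(G,(M-1)\kappa)$. This gives (i), where we take $r=0$ for the
root class. For (ii), the other $|\mathcal F|-m$ members account for at most
one new proper class each. Every further new proper class that is counted
contains at least two of the $m$ members.
\end{proof}

Our arguments repeatedly rearrange one kind of equation. If $c-j=\pm(v-u)$,
then
\begin{equation}
\label{eq:swap}
    c+\varepsilon v=j+\varepsilon u
    \qquad\text{and}\qquad
    c-\varepsilon u=j-\varepsilon v
    \qquad\text{for some }\varepsilon\in\{1,-1\}.
\end{equation}

The next two lemmas extend \cref{lem:lifted} to the case in which the
generators need only cover the points we do not yet know.

\begin{lemma}[One cross term suffices]
\label{lem:cross}
Given a nonempty $R\subseteq A$ and the polynomial $X(A,R)$, one can compute a
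list containing $A$ in $n^{O(1)}$ time.
\end{lemma}

\begin{proof}
Let $T=P_A\overline{P_R}-P_R\overline{P_A}$. It has at most $2n^2$ terms, its
exponents lie in $C-C$, and we can compute
\[
    T^2=X(A,R)^2-4QQ_R.
\]
If this is zero, then $T=0$. Otherwise write $T=\sum_it_ix^{e_i}$ with
$e_1>e_2>\cdots$ and all $t_i\ne0$. The top term of $T^2$ determines $e_1$, and
it determines $t_1$ up to sign. We try both signs. If $T_i$ is the sum of the
first $i$ terms and $T_i\ne T$, then $T^2-T_i^2=(T-T_i)(T+T_i)$ has top term
$2t_1t_{i+1}x^{e_1+e_{i+1}}$. So the terms of $T$ can be found one after
another. Finally, $P_A\overline{P_R}=(X(A,R)+T)/2$, and $n$ steps of long
division by $\overline{P_R}$ give $P_A$.
\end{proof}

\begin{lemma}[Completion]
\label{lem:completion}
Given $K\subseteq A$, $G$, and $\kappa$ with
$A\setminus K\subseteq\Lambda(G,\kappa)$, one can compute a list containing $A$
in $(\kappa n)^{O(|G|+1)}$ time.
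\end{lemma}

\begin{proof}
Let $B=C\cap\Lambda(G,\kappa)$, and compute the classes of $(G,2\kappa)$. The
root class contains $B$. If it also contains $K$, then
$A\subseteq\Lambda(G,2M\kappa)$ by \cref{lem:classes}, and \cref{lem:lifted}
applies.

Otherwise choose a proper class $J$ that meets $K$. The sets $R=K\cap J=A_J$
and $K_0=K\setminus B=A\setminus B$ are known. Let $W=(B-R)\cup(R-B)$. The
polynomial $Q-Q_{K_0}$ counts the differences of the ordered pairs of points of
$A$ that have a member $v\in A_B$. Suppose such a pair, with other member $u$,
has its difference in $W$. Then $c-j=\pm(v-u)$ for some $c\in B$ and $j\in R$.
By \eqref{eq:swap}, $j+\varepsilon u\in\Lambda(G,2\kappa)$, so $u\in A_J=R$.
Conversely, every pair in $A_B\times R$ or $R\times A_B$ is counted and has its
difference in $W$. Therefore
\[
    (Q-Q_{K_0})|_W=X(A_B,R).
\]
Adding $X(K_0,R)$ gives $X(A,R)$, and \cref{lem:cross} applies.
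\end{proof}

It remains to reach the hypothesis of \cref{lem:completion}. We do so by
updating a \emph{state} $(G,\kappa,U,K)$. Here $U$, the set of unresolved
candidates, is a union of classes of $(G,\kappa)$ that includes the root class,
and $K\subseteq C\setminus U$. The state is \emph{correct} if $K=A\setminus U$.
Its \emph{targets} are the proper classes contained in $U$.

Let $I$ be a target and let $R\subseteq C$ be a nonempty \emph{reference} set.
A set $Y\subseteq I$ \emph{passes} $R$ if
\[
    X(Y,R)=(Q-Q_{K\cup R})|_W,
    \qquad\text{where } W=(I-R)\cup(R-I).
\]
This can be checked in polynomial time. For the analysis, suppose that
$R\subseteq A$. A \emph{collision} for $(I,R)$ is a quadruple $(c,j,v,u)$ with
\[
    c\in I,\quad j\in R,\quad v\in A_U\setminus R,\quad u\in A,
    \qquad c-j=\pm(v-u),
\]
such that $v\notin I$ or $u\notin R$. We call $R$ \emph{clean} for $I$ if it is
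disjoint from $I$ and there is no collision.

\begin{lemma}[Isolation test]
\label{lem:test}
In a correct state, let $R$ be clean for a target $I$. Then $A_I$ passes $R$,
and every $Y\subseteq I$ that passes $R$ has $|Y|=|A_I|$. If $Y\ne A_I$ passes
$R$, put $V=P_Y-P_{A_I}$. Then $R$ has phase $-V/\overline V$, and no set $A_S$
with $I\subseteq S\subseteq C$ has this phase.
\end{lemma}

\begin{proof}
The polynomial $(Q-Q_{K\cup R})|_W$ counts the ordered pairs of points of $A$
that have difference in $W$ and have a member $v\notin K\cup R$. Since the
state is correct, this last condition says that $v\in A_U\setminus R$. Every
pair in $A_I\times R$ or $R\times A_I$ is counted, because $I\subseteq U$ and
$I\cap R=\emptyset$. Any other counted pair would give a collision. Thus the
polynomial equals $X(A_I,R)$, and $A_I$ passes.

If $Y$ passes too, then $V\overline{P_R}+P_R\overline V=0$. Summing the
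coefficients gives $2(|Y|-|A_I|)|R|=0$, so $|Y|=|A_I|$. If $Y\ne A_I$, then
$V\ne0$ and the same identity says that $P_R/\overline{P_R}=-V/\overline V$.
Moreover $A_I\ne\emptyset$, so $H=P_{A_S}$ is nonzero. If $H$ had the phase
$-V/\overline V$, we would have $V\overline H+H\overline V=0$. The constant
coefficient of the left side is
\[
    2\sum_eV_eH_e=2\bigl(|Y\cap A|-|A_I|\bigr).
\]
Its vanishing gives $A_I\subseteq Y$. The two sets have the same size, so they
are equal, a contradiction.
\end{proof}

\section{A Recovery Round}
\label{sec:round}

A round receives new generators and a few references as advice. It decodes the
targets that the new generators leave alone, taking a vote among the
references. The parameters are
\[
    s=\bigl\lceil40\sqrt{n\ln n}\,\bigr\rceil,\qquad
    g=\lceil300s\ln n\rceil,\qquad
    \sigma=\frac{100n}{s},\qquad
    q=\lceil1000\ln n\rceil.
\]

\begin{algorithm}[H]
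\caption{$\textsc{RecoveryRound}(G,\kappa,U,K;\,S,R_1,\dots,R_q)$}
\label{alg:round}
\begin{algorithmic}[1]
\Require A state, a set $S\subseteq C$ with $|S|\le g$, and nonempty sets
         $R_i\subseteq C$ with $|R_i|\le\sigma$
\Ensure A new state
\State $G'\gets G\cup S$, \ $\kappa'\gets4M^2\kappa$, \ $K'\gets K$
\State Compute the classes of $(G',\kappa')$, called the new classes
\ForAll{targets $I$ of the input state}
    \If{the new class containing $I$ is proper and contains no other target}
        \Comment{$I$ is \emph{stable}}
        \State List all $Y\subseteq I$ with $|Y|\le\sigma$ that pass $R_i$ for
               at least $0.9q$ indices $i$
        \If{the list consists of a single set $Y$}
            \State Mark $I$ as \emph{solved} and set $K'\gets K'\cup Y$
        \EndIf
    \EndIf
\EndFor
\State $U'\gets$ the union of the new root class and all new classes containing
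       an unsolved target
\State \Return $(G',\kappa',U',K'\setminus U')$
\end{algorithmic}
\end{algorithm}

All tests in the round use the set $K$ of the input state. For any advice, the
round takes $(\kappa n)^{O(|G|+g)}\cdot n^{O(\sigma)}$ time.

For the rest of the section, fix a correct state $(G,\kappa,U,K)$ with $\tau$
targets, and put $\kappa_1=2M\kappa$. The references will come from a partition
that lies between the old and the new classes. For $Z\subseteq C$, call the
classes of $(G\cup Z,\kappa_1)$ the \emph{blocks} of $Z$. A block is
\emph{active} if it is proper and meets $A_U$. Let $\nu(Z)$ be the number of
proper blocks that meet $A$, and let $t(Z)$ be the number of active blocks.
Both numbers are at most $n$, and neither increases when $Z$ grows. Every
active block contains a target, so $t(Z)\le\tau$.

We first exhaust the cheap ways of merging many blocks.

\begin{lemma}[Saturation]
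\label{lem:saturation}
There is a set $Z\subseteq C$ with $|Z|\le g-4s$ such that
\begin{enumerate}[label=(\roman*)]
\item $\nu(Z\cup\{r\})\ge\nu(Z)-s/200$ for every $r\in C$, and
\item $t(Z\cup Z')\ge(1-1/200)\,t(Z)$ for every $Z'\subseteq C$ with
      $|Z'|\le s+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $Z=\emptyset$. While one of the conditions fails, add the offending
$r$ or $Z'$ to $Z$. A step of the first kind lowers $\nu$ by more than $s/200$,
so there are at most $200n/s\le s/5$ of them. A step of the second kind
requires $t\ge1$ and multiplies $t$ by less than $1-1/200$, so there are at
most $200\ln n+1$ of them. In total
$|Z|\le s/5+(s+1)(200\ln n+1)\le g-4s$.
\end{proof}

Fix such a set $Z$ and its blocks, and write $t=t(Z)$. If $t\le s$, we will
finish with \cref{lem:completion}. The next two lemmas assume that $t>s$. Then
also $n>s$, which forces $t>100$.

\begin{lemma}[Collisions force merges]
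\label{lem:merge}
Suppose $t>s$. There is a set $S$ with $Z\subseteq S\subseteq C$ and $|S|\le g$
for which the following holds in \cref{alg:round}. For every stable target $I$,
there are at most $t/25$ active blocks $J$ such that $A_J$ is not clean for
$I$.
\end{lemma}

\begin{proof}
Fix any target $I$ and an element $r\in I$. By \cref{lem:classes},
$I\subseteq\Lambda(G\cup\{r\},M\kappa)$. One block contains $I$, and all others
are disjoint from $I$. For each active block $J$ that is disjoint from $I$ and
for which $A_J$ is not clean, fix one collision $(c,j,v,u)$. Note that
$v\notin J$. We sort these blocks into three groups.

\emph{Blocks with $v\in I$.} Here $u\notin J$, by the definition of a
collision. By \eqref{eq:swap},
\[
    j+\varepsilon u=c+\varepsilon v\in\Lambda(G\cup\{r\},\kappa_1).
\]
Adding $r$ to $Z$ thus merges $J$ with the block of $u$, which is either the
root block or another proper block meeting $A$. By
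\cref{lem:classes}(ii) and \cref{lem:saturation}(i), this group has at most
$s/100\le t/100$ blocks.

For the remaining blocks we have $v\notin I$, and we call $u$ the
\emph{helper} of $J$. A point of $A$ is \emph{heavy} if it is the helper of
more than $t/s$ blocks, and \emph{light} otherwise.

\emph{Blocks with a heavy helper.} There are fewer than $s$ heavy points. Let
$Z'$ consist of these points and $r$. By \eqref{eq:swap},
\[
    j-\varepsilon v=c-\varepsilon u\in\Lambda(G\cup Z',M\kappa+1)
    \subseteq\Lambda(G\cup Z',\kappa_1).
\]
Adding $Z'$ to $Z$ thus merges $J$ with the block of $v$. Since
$v\in A_U\setminus J$, that block is either the root block or another active
block. By \cref{lem:classes}(ii) and \cref{lem:saturation}(ii), this group has
at most $t/100$ blocks.

\emph{Blocks with a light helper.} For this group we choose $S$ at random.
Select each point of $A$ with probability $s/n$ and each active block with
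probability $s/t$, all independently. Let $S$ consist of $Z$, the selected
points, and one element from each selected block.

Suppose that some block $J$ of this group and its helper $u$ are both selected.
Then $u\in G'$, and $j\in\Lambda(G',M\kappa_1)$ by \cref{lem:classes}. Hence
\[
    c+\varepsilon v=j+\varepsilon u\in\Lambda(G',2M\kappa_1)
    =\Lambda(G',\kappa').
\]
As $v\in A_U\setminus I$, the point $v$ lies in another target or in the root
class. So $I$ is not stable.

Let a light point $u$ be the helper of $m_u\le t/s$ blocks. The probability
that $u$ and at least one of these blocks are selected is
\[
    \frac sn\Bigl(1-\bigl(1-\tfrac st\bigr)^{m_u}\Bigr)
    \ge\frac{s^2m_u}{2nt},
\]
where we used $1-e^{-y}\ge y/2$ for $0\le y\le1$. These events are independent
for different $u$, since each block has only one helper. If the group has more
than $t/100$ blocks, then $I$ is therefore stable with probability at most
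$\exp(-s^2/(200n))\le n^{-8}$.

There are at most $n^2$ targets. The expected number of selected points and
blocks is at most $2s$, so this number is at most $4s$ with probability at
least $1/2$. Hence there is an outcome in which $|S|\le|Z|+4s\le g$ and the
third group of every stable target has at most $t/100$ blocks. Adding up the
three groups and the block containing $I$ gives at most
$3t/100+1\le t/25$ blocks.
\end{proof}

\begin{lemma}[Progress in one round]
\label{lem:progress}
Suppose $t>s$. There is advice $S,R_1,\dots,R_q$ on which \cref{alg:round}
returns a correct state with at most $2\tau/3$ targets.
\end{lemma}

\begin{proof}
Take $S$ from \cref{lem:merge}. Since $Z\subseteq S$ and
$\kappa_1\le\kappa'$, every block lies in a single new class. In particular,
the stable targets lie in distinct proper blocks.

Call an active block $J$ \emph{small} if $|A_J|\le\sigma$. At most
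$n/\sigma=s/100\le t/100$ active blocks are not small. Draw small blocks
$J_1,\dots,J_q$ independently and uniformly, and let $R_i=A_{J_i}$. We claim
that the following hold with positive probability.
\begin{enumerate}[label=(\alph*)]
\item For every stable target $I$, at least $0.9q$ of the references are clean
      for $I$.
\item If at least $0.8q$ references have the same phase, then $A_J$ has this
      phase for at least a $0.7$ fraction of the small blocks $J$.
\end{enumerate}
By \cref{lem:merge}, a reference fails to be clean for a given stable target
with probability at most $4/99<0.05$. So a violation of (a) for one target, or
of (b) for one phase, requires an empirical frequency to exceed its mean by at
least $0.05$. By Hoeffding's inequality, this has probability at most
$e^{-q/200}\le n^{-5}$. There are at most $n^2$ targets and at most $n$ phases
to consider, which proves the claim. Fix references that satisfy (a) and (b).

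We first check correctness. Let $I$ be stable, and let $Y$ be on its list. By
(a), $Y$ passes at least $0.8q$ references that are clean for $I$. By
\cref{lem:test}, $|A_I|=|Y|\le\sigma$. Also by (a) and \cref{lem:test}, the set
$A_I$ is on the list whenever $|A_I|\le\sigma$. So if the list consists of a
single set, that set is $A_I$. Every candidate outside $U'$ lies outside $U$ or
in a solved target. It follows that $K'\setminus U'=A\setminus U'$.

Next we count the stable targets $I$ that remain unsolved. At most
$n/\sigma\le t/100$ of them have $|A_I|>\sigma$. For each of the others, the
list contains $A_I$ and a second set $Y$. Then $A_I\ne\emptyset$, so the block
$J$ containing $I$ is active. By \cref{lem:test}, the at least $0.8q$ clean
references that $Y$ passes have a common phase $\theta$, and $A_J$ does not
have phase $\theta$. Only one phase can be shared by more than half of the
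references, so $\theta$ is the same for all these targets. By (b), at least
$0.7\cdot0.99t>0.69t$ active blocks have phase $\theta$. Since distinct stable
targets lie in distinct blocks, the number $w$ of unsolved stable targets
satisfies
\[
    w\le0.01t+0.31t\le\tau/3.
\]

Let $m\le\tau-w$ be the number of targets that are not stable. Each of them
joins the new root class or shares its new class with another such target.
Apply \cref{lem:classes}(ii) to the family of all $m+w$ unsolved targets. The
number of targets of the new state is at most
\[
    w+\frac m2\le\frac{\tau+w}2\le\frac{2\tau}3.\qedhere
\]
\end{proof}

\section{Enumerating the Advice}
\label{sec:enumeration}

The advice supplied by \cref{lem:progress} depends on the unknown set $A$.
However, it consists of only $\widetilde O(\sqrt n)$ candidates per round, so
we can try every possibility. Wrong advice does no harm, since all outputs are
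verified. When the procedure of \cref{lem:completion} is run on an input that
violates its hypothesis, we stop it at the first impossible step or when it
exceeds its time bound.

\begin{algorithm}[H]
\caption{$\textsc{Turnpike}(D)$}
\label{alg:turnpike}
\begin{algorithmic}[1]
\Require A multiset $D$ of $\binom n2$ positive reals
\Ensure All $n$-point sets with minimum $0$ and distance multiset $D$
\ForAll{$\ell\le5\ln n$ and all sequences of advice for $\ell$ rounds}
    \State $(G,\kappa,U,K)\gets(\emptyset,1,C,\emptyset)$
    \State Update the state by $\ell$ calls to \textsc{RecoveryRound} with this
           advice
    \ForAll{$S\subseteq C$ with $|S|\le g$}
        \State Run the procedure of \cref{lem:completion} on
               $(K,\,G\cup S,\,2M^2\kappa)$
        \State Keep each listed set that has $n$ points, minimum $0$, and
               distance multiset $D$
    \EndFor
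\EndFor
\State \Return the sets kept, without repetitions
\end{algorithmic}
\end{algorithm}

\mainthm*

\begin{proof}
\Cref{alg:turnpike} returns only solutions. We show that it returns the fixed
solution $A$, which was arbitrary.

The initial state is correct and has fewer than $n^2$ targets. Given a correct
state, choose $Z$ by \cref{lem:saturation}. If $t(Z)>s$, run one round with the
advice of \cref{lem:progress}, and repeat. Each such round starts with
$\tau\ge t(Z)>100$ targets and multiplies their number by at most $2/3$. So
after $\ell\le\log_{3/2}n^2\le5\ln n$ rounds we reach a correct state with
$t(Z)\le s$.

In this state, let $S$ consist of $Z$ and one element from each active block.
Then $|S|\le g$. Every point of $A\setminus K=A_U$ lies in an active block or
in the root block. By \cref{lem:classes},
\[
    A\setminus K\subseteq\Lambda(G\cup S,M\kappa_1)
    =\Lambda(G\cup S,2M^2\kappa).
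\]
The algorithm tries this advice and this set $S$, and \cref{lem:completion}
then lists $A$.

For the running time, note that $g=O(\sqrt n\log^{3/2}n)$ and
$\sigma q=O(\sqrt{n\log n})$. The advice for one round has at most
$(M+1)^{g+\sigma q}$ possible values. There are $O(\log n)$ rounds, so the
number of choices of the advice and of the final set $S$ is
$2^{O(g\log^2n)}$. For every choice, we have throughout
\[
    |G|=O(g\log n)
    \qquad\text{and}\qquad
    \kappa\le(4M^2)^{5\ln n}=2^{O(\log^2n)}.
\]
Each call to \cref{alg:round} or \cref{lem:completion} therefore takes
$(\kappa n)^{O(|G|+g)}n^{O(\sigma)}=2^{O(g\log^3n)}$ time. The total is
$2^{O(g\log^3n)}=2^{O(\sqrt n\log^{9/2}n)}$, which is within the stated bound.
\end{proof}

\end{document}
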